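\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newcommand{\arr}{\longrightarrow}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\wh}{\widehat}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\title{Hyperbolic groups, profinite completions and dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the finite quotients of a hyperbolic group do not determine its dimension. For any integers $d_1,\ldots,d_m\ge 4$ we construct torsion-free, one-ended, residually finite hyperbolic groups of cohomological dimensions $d_1,\ldots,d_m$ that have isomorphic profinite completions. In particular, neither the quasi-isometry class nor the topological type of the boundary is a profinite invariant of residually finite hyperbolic groups. The same construction shows that being torsion-free is not a profinite invariant in this class. The groups come from Galois conjugate configurations of totally geodesic curves in arithmetic ball quotients.
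\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{profinite completion} $\wh G$ of a finitely generated group $G$ is the inverse limit of its finite quotients. An invariant is said to be \emph{profinite} in a class of residually finite groups if it takes equal values on any two groups of the class whose completions are isomorphic. Deciding which invariants are profinite is one of the main problems of the subject, see the surveys~\cite{bridson,kammeyerkionke}.

For word-hyperbolic groups one would like to know whether $\wh G$ determines the large-scale geometry of $G$. A basic geometric invariant is the dimension. If $G$ is hyperbolic, non-trivial and torsion-free, then by~\cite{bestvinamess,buyalolebedeva} we have
\begin{equation}
\label{eq:dimensions}
\cd G=\mathop{\mathrm{asdim}}G=\dim\partial G+1,
\end{equation}
where $\cd$ is the cohomological dimension, $\mathop{\mathrm{asdim}}$ is the asymptotic dimension, and $\partial G$ is the Gromov boundary.

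Finite quotients do detect geometry in some cases. For example, they distinguish the geometries of closed $3$-manifolds~\cite{wiltonzalesskii}. On the other hand, lattices of higher rank with isomorphic completions may have different dimensions, see~\cite{aka} and~\cite[Section~5]{hughesng}. A hyperbolic group may also share its completion with a subgroup that is not finitely presented~\cite{bridsongrunewald}.

Less is known when both groups are hyperbolic. G.~Baumslag~\cite{baumslag} found non-isomorphic virtually cyclic groups with the same completion. The work closest to ours is that of M.~Stover~\cite{stover}. Following J.~Milne and J.~Suh~\cite{milnesuh}, he used conjugation of Shimura varieties to produce non-isomorphic cocompact lattices in $\PU(n,1)$ with isomorphic completions. In both cases the groups are quasi-isometric to each other. To our knowledge, it has remained open whether two residually finite hyperbolic groups with isomorphic completions must be quasi-isometric, or even have the same dimension. We answer both questions in the negative.

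Our main result (Theorem~\ref{th:dimension}) states that for arbitrary integers $d_1,\ldots,d_m\ge 4$ there exist torsion-free, one-ended, residually finite hyperbolic groups $G_1,\ldots,G_m$ such that $\wh G_1\cong\cdots\cong\wh G_m$ and $\cd G_a=d_a$. If the numbers $d_a$ are distinct, then by~\eqref{eq:dimensions} the boundaries of these groups are pairwise non-homeomorphic. Since hyperbolic groups need not be residually finite~\cite{openai}, residual finiteness is an essential part of the statement.

We deduce this from Theorem~\ref{th:main}, which also controls the finite subgroups. It implies that a torsion-free hyperbolic group can have the same completion as a hyperbolic group with torsion, both being residually finite (Subsection~\ref{ss:torsion}).

The construction starts with a compact quotient $X=\Gamma\backslash\B$ of the complex hyperbolic plane, finitely many totally geodesic curves in $X$, and some of their intersection points. We add to $\Gamma$ an involution for every lift of a curve, and require two involutions to commute if their lifts cross above one of the chosen points. The result is a graph-wreath product in the sense of~\cite{krophollermartino}, and a version of the reflection group trick of M.~Davis~\cite{davis}. Its finite quotients have an algebro-geometric description. Therefore, as in J.-P.~Serre's example of non-homeomorphic conjugate varieties~\cite{serre}, they do not change when we apply an automorphism of $\C$.

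The geometry of the configuration does change. We show in Proposition~\ref{pr:scatter} that, in a congruence tower, conjugation moves any two rational points arbitrarily far from each other. A tight bunch of crossing lines, which generates a Coxeter group of large dimension, is thus turned into a tree of lines, which adds nothing to the dimension. The last section describes the two simplest instances. The method says nothing about groups of dimension $2$ or $3$.

\section{Basic notions and known results}

\subsection{Coxeter groups and actions on trees}

For a simplicial graph $L$, possibly infinite, the \emph{right-angled Coxeter group} $W_L$ is generated by involutions $s_\ell$, one for each vertex $\ell$, subject to the condition that involutions of adjacent vertices commute.

We use the following facts, see~\cite{davis}. If $S$ is an induced subgraph of $L$, then $W_S\arr W_L$ is injective. Every finite subgroup of $W_L$ is conjugate into $W_S$ for a clique $S$. If $L$ is finite, then $W_L$ is linear, hence residually finite and virtually torsion-free. It is hyperbolic if and only if $L$ has no induced cycle of length four. The next theorem is proved in~\cite{januszkiewiczswiatkowski}.

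\begin{theorem}
\label{th:JS}
For every $d\ge 1$ there is a finite graph $\Delta$ such that $W_\Delta$ is hyperbolic and $\vcd W_\Delta=d$.
\end{theorem}

An action on a tree is \emph{acylindrical} if all sufficiently long paths have finite pointwise stabilizers. We need the following case of the combination theorem of M.~Bestvina and M.~Feighn, see~\cite{bestvinafeighn,kapovich}.

\begin{theorem}
\label{th:combination}
Let $G$ be the fundamental group of a finite graph of hyperbolic groups, in which the edge groups are quasiconvex in the adjacent vertex groups. If the action of $G$ on the Bass--Serre tree is acylindrical, then $G$ is hyperbolic.
\end{theorem}

Recall also that if a group $G$ acts on a tree without inversions, then
\begin{equation}
\label{eq:cdtree}
\cd G\le\max\bigl\{\sup\nolimits_v\cd G_v,\ 1+\sup\nolimits_e\cd G_e\bigr\},
\end{equation}
where $G_v$ and $G_e$ are the stabilizers of vertices and edges.

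\subsection{Ball quotients and geodesic curves}

Let $\B$ be the complex hyperbolic plane, i.e., the set of negative one-dimensional subspaces of a hermitian space of signature $(2,1)$. We normalize the metric so that $\B$ is CAT$(-1)$.

A \emph{line} is a complex geodesic of $\B$. It consists of the points orthogonal to a positive vector, called its \emph{polar vector}. Lines are convex, and two distinct lines have at most one common point in $\B\cup\partial\B$. We say that two distinct lines \emph{cross} if they meet in $\B$.

A \emph{ball quotient} is a manifold $X=\Gamma\backslash\B$, where $\Gamma<\PU(2,1)$ is a torsion-free cocompact lattice. It is a smooth projective surface. The group $\Gamma$ is hyperbolic and one-ended, and $\cd\Gamma=4$.

\begin{defi}
Suppose that the stabilizer $\Gamma_\ell$ of a line $\ell$ acts on $\ell$ cocompactly. Then the natural map $f:\Gamma_\ell\backslash\ell\arr X$ is called a \emph{geodesic curve}. The lines $\gamma\ell$, $\gamma\in\Gamma$, are its \emph{lifts}.
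\end{defi}

The lifts of a geodesic curve form a locally finite family. It follows that $f$ is birational onto its image. We denote by $N_r(Y)$ the closed $r$-neighborhood of a set $Y$.

\begin{lemma}
\label{lem:overlap}
Let $\cL$ be the set of lifts of finitely many geodesic curves in $X$. There is a function $\beta$ such that $N_r(\ell)\cap N_r(\ell')$ has diameter at most $\beta(r)$ for all $r\ge 0$ and all distinct $\ell,\ell'\in\cL$.
\end{lemma}

\begin{proof}
The sets $N_r(\ell)\cap N_r(\ell')$ are convex. Suppose that, for some $r$, they contain arbitrarily long geodesic segments. Move the midpoints of the segments to a fixed compact set by elements of $\Gamma$. By local finiteness, we may assume that the pair $\ell,\ell'$ is the same for all of them. A limit of the segments is then a complete geodesic with both ends in $\partial\ell\cap\partial\ell'$, which is impossible.
\end{proof}

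Let $\tau$ be a field automorphism of $\C$. We denote by $\tau X$ the base change of a variety $X$ along $\tau$. A \emph{$\tau$-isomorphism} $\sigma:X\arr X'$ is an isomorphism of varieties $\tau X\cong X'$. It induces a bijection between the sets of complex points, usually discontinuous, which we also denote by $\sigma$. It transforms a morphism $f:C\arr X$ into a morphism $\tau f:\tau C\arr X'$.

The next lemma follows from a well-known numerical characterization of geodesic curves, compare~\cite{mollertoledo}.

\begin{lemma}
\label{lem:curves}
A $\tau$-isomorphism between ball quotients transforms geodesic curves into geodesic curves.
\end{lemma}

\begin{proof}
Let $C$ be a smooth connected projective curve of genus $g\ge 2$, and let $f:C\arr X$ be birational onto its image. Give $C$ the hyperbolic metric of the same curvature as a line. By the Schwarz lemma, the lift of $f$ to the universal covers does not increase lengths. If it preserves the length of some non-zero tangent vector, then it is an isometry onto a line.

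The first Chern form of the canonical bundle $K_X$ is a constant positive multiple of the K\"ahler form. Integrating it over $C$, we get $\deg f^*K_X\le 3(g-1)$, with equality if and only if the lift is an isometry onto a line $\ell$. In that case $\pi_1(C)$ is mapped to a finite index subgroup of $\Gamma_\ell$, and the index is one because $f$ is birational.

So $f$ is a geodesic curve if and only if $\deg f^*K_X=3(g-1)$. This equality and birationality are preserved by base change along $\tau$.
\end{proof}

\subsection{Conjugation of Shimura varieties}
\label{ss:shimura}

Fix a totally real field $F$ of degree $m\ge 2$ with real embeddings $v_1,\ldots,v_m$, and put $E=F(\sqrt{-1})$. Let $\A$ be the ring of finite ad\`eles of $F$.

For each $a$ choose an algebraic integer $c_a\in F$ that is negative under $v_a$ and positive under the other embeddings. Let $V_a$ be the space $E^3$ with the hermitian form $\mathrm{diag}(1,1,c_a)$, and let $H_a=\PU(V_a)$. This is an adjoint algebraic group over $F$. Its group of real points is $\PU(2,1)$ at $v_a$ and is compact at the other places. An extension of $v_a$ to $E$ gives a faithful action of $H_a(F)$ on $\B$.

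A point of $\B$ is \emph{$a$-rational} if it is spanned by a vector of $V_a$. A line is \emph{$a$-rational} if it has a polar vector in $V_a$. Such lines are dense in the space of all lines, and if two of them cross, then they do so at an $a$-rational point. The geodesic symmetry $\iota_p$ at an $a$-rational point $p$ belongs to $H_a(F)$.

For a neat compact open subgroup $K<H_a(\A)$ put
\[
\Sh_a(K)=H_a(F)\backslash(\B\times H_a(\A)/K).
\]
This is a smooth projective surface. Its connected components are the ball quotients of the groups $H_a(F)\cap gKg^{-1}$, $g\in H_a(\A)$. Every $a$-rational line has a cocompact stabilizer in each of these groups, since the unitary group of the orthogonal complement of its polar vector is anisotropic over $F$.

As $H_a$ has trivial center, the inverse limit of the sets $\Sh_a(K)$ is
\[
\Sh_a=H_a(F)\backslash(\B\times H_a(\A)),
\]
see~\cite[Section~5]{milneintro}. We write $[x,g]$ for the class of $(x,g)$. The group $H_a(\A)$ acts on $\Sh_a$ by the \emph{Hecke translations} $[x,g]\cdot h=[x,gh]$.

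\begin{theorem}
\label{th:conjugation}
For each $a$, and a suitable extension of $v_a$ to $E$, there exist an automorphism $\tau_a$ of $\C$ and an isomorphism $H_1\cong H_a$ of algebraic groups over $\A$ with the following property. If we identify $H_1(\A)$ with $H_a(\A)$, then there are $\tau_a$-isomorphisms $\Sh_1(K)\arr\Sh_a(K)$, for all neat $K$, that are compatible with the change of $K$ and with the Hecke translations.
\end{theorem}

This is a special case of Langlands' conjecture on conjugation of Shimura varieties, proved by J.~Milne, K.-y.~Shih and M.~Borovoi, see~\cite[Theorem~II.4.2]{milnecanonical}. The general theorem gives such isomorphisms with $H_a$ replaced by an inner twist $H'$ of $H_1$. By~\cite[Theorem~1.3 and Remark~1.6]{milnesuh}, $H'$ is an $F$-group isomorphic to $H_1$ over $\A$, and its real forms are those of $H_1$ permuted by $\tau_a$. Choose $\tau_a$ so that the non-compact form is at $v_a$. The central simple $E$-algebra defining $H'$ splits at all places, so $H'$ comes from a hermitian form on $E^3$. Such forms are determined up to a scalar by their signatures, hence $H'\cong H_a$.

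We identify all the groups $H_a(\A)$ using Theorem~\ref{th:conjugation}. The identifications preserve the function $g\mapsto\tr\Ad g\in\A$. We get equivariant bijections $\sigma_a:\Sh_1\arr\Sh_a$, where $\sigma_1$ is the identity, and we put $\sigma_{ab}=\sigma_b\sigma_a^{-1}$.

Let $o\in\B$ be a base point. We may assume that $\sigma_a[o,1]$ has the form $[x,1]$ for every $a$. To achieve this, compose $\sigma_a$ with a Hecke translation and change the identification of the groups by the corresponding inner automorphism.

Fix neat compact open subgroups $K_1\ge K_2\ge\cdots$, normal in $K_1$ and with trivial intersection. Put
\[
\Gamma_{a,n}=H_a(F)\cap K_n,\qquad X_{a,n}=\Gamma_{a,n}\backslash\B.
\]
By our normalization, $\sigma_{ab}$ induces $\tau_b\tau_a^{-1}$-isomorphisms $X_{a,n}\arr X_{b,n}$ that commute with the coverings $X_{a,n+1}\arr X_{a,n}$. The groups $\Gamma_{a,n}$ are normal in $\Gamma_{a,1}$ and have trivial intersection. Hence the injectivity radius of $X_{a,n}$ tends to infinity with $n$.

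\section{Configurations of curves}

\subsection{Conjugates of rational points}

\begin{proposition}
\label{pr:scatter}
Let $a\ne b$. Let $p$ and $q$ be distinct $a$-rational points of $\B$, and let $p_n,q_n$ be their images in $X_{a,n}$. Then the distance between $\sigma_{ab}(p_n)$ and $\sigma_{ab}(q_n)$ in $X_{b,n}$ tends to infinity as $n\to\infty$.
\end{proposition}

\begin{proof}
The distances do not decrease with $n$. Suppose that they are bounded by a number $C$. Write $\sigma_{ab}[p,1]=[x,g]$ and $\sigma_{ab}[q,1]=[y,h]$. Then the sets
\[
S_n=\{\gamma\in H_b(F)\;:\;\gamma h\in gK_n,\ d(x,\gamma y)\le C\}
\]
are non-empty and nested. The set $S_1$ is finite, because it lies in one coset of the discrete group $H_b(F)\cap gK_1g^{-1}$. So some $\gamma$ belongs to all $S_n$, and then $\gamma h=g$. Replacing $(y,h)$ by $(\gamma y,\gamma h)$, we may assume that $h=g$.

The Hecke translation by $\iota_p$ fixes $[p,1]$, since $[p,\iota_p]=[\iota_p^{-1}p,1]=[p,1]$. By equivariance, it fixes $[x,g]$. Thus $g\iota_p=\delta g$ for some $\delta\in H_b(F)$, i.e., $g\iota_pg^{-1}\in H_b(F)$. In the same way $g\iota_qg^{-1}\in H_b(F)$.

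Put $t=\iota_p\iota_q\in H_a(F)$ and $t'=gtg^{-1}\in H_b(F)$. The elements $\tr\Ad t$ and $\tr\Ad t'$ of $F$ have the same image in $\A$, so they are equal.

As $p\ne q$, the isometry $t$ is a non-trivial transvection. It is represented by a matrix with eigenvalues $e^s,1,e^{-s}$, where $s>0$. Therefore
\[
v_a(\tr\Ad t)=(1+2\cosh s)^2-1>8.
\]
But $H_b$ has dimension $8$ and is compact at $v_a$, so $|v_a(\tr\Ad t')|\le 8$. This is a contradiction.
\end{proof}

\subsection{The group of a configuration}

Let $\Delta$ be a finite simplicial graph with vertex set $I$.

\begin{defi}
A \emph{$\Delta$-configuration} in a ball quotient $X=\Gamma\backslash\B$ consists of
\begin{enumerate}
\item geodesic curves $f_i:C_i\arr X$, $i\in I$, with pairwise distinct images;
\item for every edge $e=\{i,j\}$ of $\Delta$, points $x_{e,i}\in C_i$ and $x_{e,j}\in C_j$ that have the same image $x_e\in X$.
\end{enumerate}
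\end{defi}

We associate a graph $L$ with a configuration. Its vertices are the lifts of the curves, and the lifts of $f_i$ are said to have \emph{type} $i$.

A point of $C_i$ is the same as a $\Gamma$-orbit of pairs $(\ell,z)$, where $\ell$ is a line of type $i$ and $z\in\ell$. So, for every preimage $z\in\B$ of $x_e$, the points $x_{e,i}$ and $x_{e,j}$ determine two lines through $z$, of types $i$ and $j$. We join these lines by an edge of $L$, and call it the edge of \emph{type} $e$ with \emph{center} $z$.

The graph $L$ is simplicial. The group $\Gamma$ acts on it, and the orbits of vertices and of edges are their types.

\begin{defi}
The \emph{group of the configuration} is $G=W_L\rtimes\Gamma$, where $\gamma s_\ell\gamma^{-1}=s_{\gamma\ell}$. We denote by $\chi:G\arr(\Z/2\Z)^I$ the epimorphism that is trivial on $\Gamma$ and sends $s_\ell$ to the basis vector indexed by the type of $\ell$.
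\end{defi}

The group $G$ is generated by $\Gamma$ and one involution of each type.

\begin{lemma}
\label{lem:elementary}
The group $G$ is one-ended, and $\ker\chi$ is torsion-free.
\end{lemma}

\begin{proof}
Let $G$ act on a tree with finite edge stabilizers. Since $\Gamma$ is one-ended, it fixes a vertex. This is the only fixed vertex of the infinite group $\Gamma_\ell$, so it is fixed by the involution $s_\ell$, which commutes with $\Gamma_\ell$. Hence $G$ fixes a vertex, and $G$ is one-ended by Stallings' theorem.

An element of finite order lies in $W_L$, because $\Gamma$ is torsion-free. So it is conjugate into $W_S$ for a clique $S$. The vertices of $S$ have distinct types, hence $\chi$ is injective on $W_S$.
\end{proof}

By Lemma~\ref{lem:curves}, a $\tau$-isomorphism $X\arr X'$ of ball quotients transforms a $\Delta$-configuration in $X$ into one in $X'$. We call such configurations \emph{conjugate}.

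\begin{proposition}
\label{pr:completion}
Let $G$ and $G'$ be the groups of conjugate configurations, with the epimorphisms $\chi$ and $\chi'$. Then there is an isomorphism $\wh G\cong\wh{G'}$ that carries $\chi$ to $\chi'$.
\end{proposition}

\begin{proof}
Let $\Phi$ be a finite group. A homomorphism $G\arr\Phi$ is a pair consisting of a homomorphism $\rho:\Gamma\arr\Phi$ and a function $u$ from the vertex set of $L$ to $\Phi$, such that
\[
u(\gamma\ell)=\rho(\gamma)u(\ell)\rho(\gamma)^{-1},\qquad u(\ell)^2=1,
\]
and the values of $u$ at adjacent vertices commute.

Giving $\rho$ is the same as giving, up to isomorphism, a principal $\Phi$-cover $Y=\Gamma\backslash(\B\times\Phi)\arr X$ with a marked point above the base point of $X$. If $\ell$ has type $i$, then $f_i^*Y=\Gamma_\ell\backslash(\ell\times\Phi)$. The automorphisms of this principal cover of $C_i$ are the left multiplications by the elements of $\Phi$ that centralize $\rho(\Gamma_\ell)$. So they correspond to the equivariant functions $u$ on the lines of type $i$.

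Let $\alpha_i$ be the automorphism corresponding to $u$. Consider an edge $\{\ell,\ell'\}$ of type $e=\{i,j\}$. Its center identifies the fiber of $Y$ over $x_e$ with $\Phi$. This fiber is also the fiber of $f_i^*Y$ over $x_{e,i}$ and the fiber of $f_j^*Y$ over $x_{e,j}$. The automorphisms $\alpha_i$ and $\alpha_j$ act on it as the left multiplications by $u(\ell)$ and $u(\ell')$.

Consequently, $\Hom(G,\Phi)$ is the set of isomorphism classes of the following data: a pointed principal $\Phi$-cover $Y\arr X$, and automorphisms $\alpha_i$ of the covers $f_i^*Y$, such that $\alpha_i^2=1$ and, for every edge $e=\{i,j\}$, the automorphisms $\alpha_i$ and $\alpha_j$ commute on the fiber over $x_e$.

By the Riemann existence theorem, these data are algebraic. Take the image of the base point of $X$ as the base point of $X'$. Then base change along $\tau$ gives a bijection $\Hom(G,\Phi)\arr\Hom(G',\Phi)$, which is natural in $\Phi$. A natural bijection between these functors on finite groups is induced by an isomorphism of the profinite completions.

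Finally, $\chi$ corresponds to the trivial cover on which $\alpha_i$ is the translation by the $i$th basis vector. So the bijection sends $\chi$ to $\chi'$.
\end{proof}

\subsection{Residual finiteness}

Residual finiteness of graph-wreath products reduces to separating vertices and non-edges in finite quotients of the graph, see~\cite{needham} for a general criterion. In our case congruence subgroups are sufficient for this.

\begin{proposition}
\label{pr:rf}
The group of any configuration in $X_{a,n}$ is residually finite.
\end{proposition}

\begin{proof}
Write $V=V_a$, and let $\mathcal O$ be the ring of integers of $E$. Let $\Lambda(M)$ be the group of matrices in $\SU(V)\cap\mathrm{GL}_3(\mathcal O)$ congruent to $1$ modulo $M$. For a suitable $M\ge 3$, the group $\Lambda=\Lambda(M)$ maps isomorphically onto a subgroup of finite index in $\Gamma_{a,n}$. It is enough to prove that $W_L\rtimes\Lambda$ is residually finite. Put $\Lambda_k=\Lambda(M\cdot k!)$.

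Let us first choose polar vectors of the vertices of $L$. The commutator subgroup of the stabilizer $\Lambda_\ell$ fixes the polar vectors of $\ell$. It fixes no other non-zero vectors, as it acts on $\ell$ as a non-elementary Fuchsian group. Its matrices have entries in $E$, so $\ell$ has a polar vector in $V$.

An element of $\Lambda_\ell$ multiplies this vector by some $\lambda\in E$ with $\lambda\bar\lambda=1$. The number $(\lambda-1)/M$ is an algebraic integer, and all its conjugates have absolute value at most $2/M<1$. Hence $\lambda=1$. It follows that we can choose polar vectors $w_\ell\in\mathcal O^3$ so that $w_{\gamma\ell}=\gamma w_\ell$ for all $\gamma\in\Lambda$.

Let $\ell\ne\ell'$ be vertices of $L$. We claim that for all large $k$:
\begin{enumerate}
\item the orbits $\Lambda_k\ell$ and $\Lambda_k\ell'$ are distinct;
\item if $\ell$ and $\ell'$ are not adjacent, then no edge joins these two orbits.
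\end{enumerate}
If $\ell'\in\Lambda_k\ell$, then $w_{\ell'}\equiv w_\ell$ modulo $M\cdot k!$. This proves (1).

Suppose that an edge joins the two orbits for infinitely many $k$. There are finitely many $\Lambda$-orbits of oriented edges. So there is an edge $(\mu,\mu')$ and, for infinitely many $k$, an element $\gamma_k\in\Lambda$ such that
\begin{equation}
\label{eq:congruence}
\gamma_kw_\mu\equiv w_\ell,\qquad\gamma_kw_{\mu'}\equiv w_{\ell'}\pmod{M\cdot k!}.
\end{equation}
Therefore, the pairs $(w_\mu,w_{\mu'})$ and $(w_\ell,w_{\ell'})$ have the same Gram matrix. It is non-degenerate, because $\mu$ and $\mu'$ cross. By Witt's theorem, some unitary transformation $g$ of $V$ maps the first pair to the second. Multiplying $g$ by a scalar on the orthogonal complement of the pair, we may assume that $g\in\SU(V)$.

Define the cross product on $V$ by $\langle z,x\times y\rangle=\det(x,y,z)$. It commutes with $\SU(V)$, and the vectors $w_\mu$, $w_{\mu'}$, $w_\mu\times w_{\mu'}$ form a basis of $V$. By~\eqref{eq:congruence}, $\gamma_k$ converges to $g$ on the first two vectors of this basis in the topology of $V\otimes_F\A$. So it also does on the third, and the matrices $\gamma_k$ converge to $g$ ad\`elically. It follows that $g$ is integral and congruent to $1$ modulo $M$, i.e., $g\in\Lambda$. Hence $(\ell,\ell')=(g\mu,g\mu')$ is an edge. This proves (2).

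Elements of $W_L\rtimes\Lambda$ outside $W_L$ survive in finite quotients of $\Lambda$. Let $x\in W_L$ be non-trivial. Then $x\in W_S$ for a finite induced subgraph $S$.

Let $L_k$ be the finite simplicial graph on the set of $\Lambda_k$-orbits of vertices, in which two orbits are adjacent if an edge of $L$ joins them. It has no loops, since adjacent vertices have different types. By (1) and (2), $S$ embeds into $L_k$ as an induced subgraph when $k$ is large. Then $x$ survives under the natural homomorphism
\[
W_L\rtimes\Lambda\arr W_{L_k}\rtimes(\Lambda/\Lambda_k).
\]
The target is virtually a finitely generated Coxeter group, so it is residually finite.
\end{proof}

\section{Dimension of the groups}

\subsection{Sparse configurations}

Consider a configuration in $X=\Gamma\backslash\B$, with the graph $L$ and the group $G$.

\begin{defi}
The configuration is \emph{$(D,R)$-sparse} if there is a $\Gamma$-invariant family of finite subgraphs of $L$, called \emph{clusters}, and an equivariant choice of a \emph{center} $z_c\in\B$ for every cluster $c$, such that
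\begin{enumerate}
\item there are finitely many orbits of clusters, and every edge of $L$ belongs to exactly one cluster;
\item every line of a cluster $c$ passes within distance $D$ of $z_c$;
\item if distinct clusters have a common line, then their centers are at distance at least $R$.
\end{enumerate}
The \emph{incidence graph} $T$ is the bipartite graph in which every cluster is joined to its lines.
\end{defi}

The group $\Gamma$ acts freely on the set of clusters, since it acts freely on $\B$. The next lemma is proved by a ping-pong argument of the usual kind, compare~\cite{gitik}.

\begin{lemma}
\label{lem:pingpong}
For every $D$ and every function $\beta$ there is $R$ with the following property. Suppose that a configuration is $(D,R)$-sparse, and that its lines satisfy the conclusion of Lemma~\ref{lem:overlap} with the function $\beta$. Then $T$ is a forest, the stabilizers of its components are quasiconvex in $\Gamma$, and the stabilizers of distinct components intersect trivially.
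\end{lemma}

\begin{proof}
Let $\delta$ be a constant such that the geodesic triangles of $\B$ are $\delta$-thin. Consider a path $c_0,\ell_1,c_1,\ldots,\ell_k,c_k$ in $T$ without backtracking, where $k\ge 1$, and put $z_j=z_{c_j}$.

The segment $[z_{j-1},z_j]$ has length at least $R$, and it lies in $N_D(\ell_j)$ by convexity. The two segments issuing from $z_j$ stay $\delta$-close for a length equal to the Gromov product $(z_{j-1}|z_{j+1})_{z_j}$. Since $\ell_j\ne\ell_{j+1}$, this product is at most $\beta(D+\delta)$.

By the local-to-global principle for hyperbolic spaces, there are constants $R_0$ and $\epsilon$, depending only on $\delta$ and $\beta(D+\delta)$, such that the following holds for $R\ge R_0$. We have $z_0\ne z_k$, and the broken geodesic $z_0z_1\ldots z_k$ is within Hausdorff distance $\epsilon$ of $[z_0,z_k]$. Take
\[
R>\max\{R_0,\ 2\epsilon+2\beta(D+\epsilon)\}.
\]
Since $z_0\ne z_k$, the graph $T$ has no cycles.

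Let $T_0$ be a component of $T$, let $P$ be its stabilizer, and let $Z$ be the union of its lines. Take points $x\in\ell$ and $y\in\ell'$ on distinct lines of $T_0$, and let $\ell,c_0,\ldots,c_k,\ell'$ be the path connecting these lines. The segments $[x,z_0]$, $[z_0,z_k]$ and $[z_k,y]$ lie in $N_{D+\epsilon}(Z)$. Hence $[x,y]\subset N_{D+\epsilon+2\delta}(Z)$, and $Z$ is quasiconvex. The group $P$ contains the stabilizers of the lines of $T_0$ and has finitely many orbits on these lines. So it acts on $Z$ cocompactly, and it is quasiconvex.

Let $\gamma\in P$ be non-trivial, and let $A\subset\B$ be its axis. We claim that $A$ is a union of segments of length at least $R-2\epsilon$, each of which lies in the $(D+\epsilon)$-neighborhood of a line of $T_0$.

If $\gamma$ fixes a vertex of $T_0$, then this vertex is a line, and it contains $A$. Otherwise, $\gamma$ translates a bi-infinite path $\ldots,c_{j-1},\ell_j,c_j,\ldots$ in $T_0$. The segments $[z_{-k},z_k]$ converge to $A$, so every $z_j$ is within distance $\epsilon$ of a point $z_j'\in A$. The segments $[z_{j-1}',z_j']$ cover $A$, have length at least $R-2\epsilon$, and lie in $N_{D+\epsilon}(\ell_j)$. This proves the claim.

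Suppose that $\gamma$ also stabilizes a component $T_1$. Take one of the above segments for $T_0$, and a segment for $T_1$ that contains its midpoint. Their intersection has length at least $(R-2\epsilon)/2>\beta(D+\epsilon)$. So the corresponding lines coincide, and $T_0=T_1$.
\end{proof}

\begin{proposition}
\label{pr:hyperbolic}
Suppose that the conclusions of Lemma~\ref{lem:pingpong} hold, and that $W_c$ is hyperbolic for every cluster $c$. Then $G$ is hyperbolic, and
\[
\cd\ker\chi=\max\{4,\ \max\nolimits_c\vcd W_c\}.
\]
\end{proposition}

\begin{proof}
Since $T$ is a forest, every cluster is an induced subgraph of $L$, so $W_c$ is a subgroup of $G$. Denote by $d$ the right-hand side of the equality, and put $G^0=\ker\chi$. This group is torsion-free by Lemma~\ref{lem:elementary}. It contains $\Gamma$ and a finite index subgroup of each $W_c$. Therefore $\cd G^0\ge d$.

Let $T_1,\ldots,T_r$ be representatives of the $\Gamma$-orbits of components of $T$, and let $P_j$ be the stabilizer of $T_j$. Let $W_j$ be the subgroup generated by the involutions $s_\ell$ for the lines $\ell$ of $T_j$, and put $Q_j=W_j\rtimes P_j$.

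Every edge of $L$ lies in a cluster. So $W_j$ is the fundamental group of a tree of groups over $T_j$, with vertex groups $W_c$ and $\langle s_\ell\rangle$ and with edge groups $\langle s_\ell\rangle$. The action of $W_j$ on its Bass--Serre tree extends to a cocompact action of $Q_j$. Since $P_j$ acts freely on clusters, the vertex stabilizers of this action are conjugates of the groups $W_c$ and $\langle s_\ell\rangle\times\Gamma_\ell$, and the edge stabilizers have order two.

It follows that $Q_j$ is hyperbolic, and by~\eqref{eq:cdtree} that $\cd(G^0\cap Q_j)\le d$. Applying~\eqref{eq:cdtree} to the action of $P_j$ on $T_j$, we also get $\cd P_j\le 2$.

The group $W_L$ is the free product of the groups $\gamma W_j\gamma^{-1}$, where $1\le j\le r$ and $\gamma\in\Gamma/P_j$. Hence $G$ is the fundamental group of a star of groups. Its central vertex group is $\Gamma$, the other vertex groups are $Q_1,\ldots,Q_r$, and the edge groups are $P_1,\ldots,P_r$.

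The subgroup $P_j$ is quasiconvex in $\Gamma$ by assumption. It is quasiconvex in $Q_j$ because it is a retract. Stabilizers of distinct components of $T$ intersect trivially, so any two distinct edges at a central vertex of the Bass--Serre tree have trivial common stabilizer. Thus the action is acylindrical, and $G$ is hyperbolic by Theorem~\ref{th:combination}.

Finally, inequality~\eqref{eq:cdtree} for the action of the normal subgroup $G^0$ on this tree gives $\cd G^0\le\max\{4,d,3\}=d$.
\end{proof}

\subsection{Groups with a common completion}

We identify the elements of $(\Z/2\Z)^I$ with subsets of $I$.

\begin{theorem}
\label{th:main}
Let $m\ge 2$. Let $\Delta_1,\ldots,\Delta_m$ be finite graphs without induced cycles of length four, each having at least one edge. Let $\Delta$ be their disjoint union, and let $I$ be its vertex set. Then there exist groups $G_1,\ldots,G_m$ and epimorphisms $\chi_b:G_b\arr(\Z/2\Z)^I$ satisfying the following conditions.
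\begin{enumerate}
\item Every $G_b$ is one-ended, residually finite and hyperbolic.
\item For all $a,b$ there is an isomorphism $\wh G_a\cong\wh G_b$ carrying $\chi_a$ to $\chi_b$.
\item The group $\ker\chi_b$ is torsion-free, and its cohomological dimension is equal to $\max\{4,\vcd W_{\Delta_b}\}$.
\item A non-empty subset of $I$ is the image of an element of finite order of $G_b$ if and only if it is a vertex of $\Delta$, an edge of $\Delta$, or a clique of $\Delta_b$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use the notation of Subsection~\ref{ss:shimura} for a totally real field of degree $m$.

Let us choose an $a$-rational line $\ell_i$ for every $a$ and every vertex $i$ of $\Delta_a$, so that:
\begin{itemize}
\item[(a)] for each $a$, the lines $\ell_i$, $i\in\Delta_a$, cross pairwise, and distinct pairs cross at distinct points;
\item[(b)] the curves defined by the lines $\ell_i$ in the surfaces $X_{a,1}$ have pairwise distinct images after they are transported to $X_{1,1}$ by the maps $\sigma_{a1}$.
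\end{itemize}
Condition (a) is open. In the unit ball of $\C^2$ it is satisfied by the lines $z_2=tz_1+\eta t^2$ for $t=1,2,\ldots,|I|$ and small $\eta>0$. Indeed, the lines with parameters $t$ and $t'$ cross at the point $(-\eta(t+t'),-\eta tt')$. So (a) holds whenever the lines $\ell_i$ are chosen from suitable non-empty open sets. We choose them one by one. At each step (b) excludes only the lifts of finitely many geodesic curves, which form a locally finite family. Since $a$-rational lines are dense, the choice is possible.

For an edge $e=\{i,j\}$ of $\Delta_a$, let $p_e$ be the common point of $\ell_i$ and $\ell_j$. It is $a$-rational. For every $n$, the lines $\ell_i$ and the points $p_e$ define a $\Delta_a$-configuration in $X_{a,n}$. Transport it to $X_{b,n}$ by $\sigma_{ab}$, and take the union over $a$. By (b), the result is a $\Delta$-configuration in $X_{b,n}$. For a fixed $n$, the $m$ configurations obtained in this way are conjugate to each other.

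Fix $b$, and let $L$ be the graph of the configuration in $X_{b,n}$. Its lines are lifts of the curves of the configuration in $X_{b,1}$. So they satisfy the conclusion of Lemma~\ref{lem:overlap} with a function $\beta$ that does not depend on $n$.

We define clusters of two kinds. The lines $\ell_i$, $i\in\Delta_b$, and the edges $\{\ell_i,\ell_j\}$, for $\{i,j\}$ an edge of $\Delta_b$, form a subgraph $c_0$ of $L$ isomorphic to $\Delta_b$. The clusters of the first kind are the subgraphs $\gamma c_0$, $\gamma\in\Gamma_{b,n}$, with centers $\gamma o$. The clusters of the second kind are the single edges of $L$ whose types do not belong to $\Delta_b$, with their own centers.

The group $\Gamma_{b,n}$ acts freely and transitively on the edges of each type, so every edge belongs to exactly one cluster. Every line of a cluster passes within distance $D=\max_{i\in\Delta_b}d(o,\ell_i)$ of its center, and $D$ does not depend on $n$.

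Consider two distinct clusters with a common line. There are two possibilities.

If both are of the first kind, or if they are edges of the same type, then their centers are distinct points of one $\Gamma_{b,n}$-orbit. The distance between them is at least twice the injectivity radius of $X_{b,n}$.

Otherwise, they are edges of distinct types $e$ and $e'$, which belong to the same graph $\Delta_a$ with $a\ne b$. By (a), we have $p_e\ne p_{e'}$. The centers lie above the conjugates of the images of $p_e$ and $p_{e'}$ in $X_{a,n}$. By Proposition~\ref{pr:scatter}, the distance between these conjugates in $X_{b,n}$ tends to infinity with $n$.

It follows that, for any given $R$, the configuration in $X_{b,n}$ is $(D,R)$-sparse for all large $n$. Choose $n$ so large that Lemma~\ref{lem:pingpong} applies for every $b$. Let $G_b$ be the group of the configuration in $X_{b,n}$, and let $\chi_b$ be its epimorphism $\chi$.

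The Coxeter groups of the clusters are $W_{\Delta_b}$ and $(\Z/2\Z)^2$, and both are hyperbolic. Conditions (1) and (3) now follow from Lemma~\ref{lem:elementary} and Propositions~\ref{pr:rf} and~\ref{pr:hyperbolic}. Condition (2) is Proposition~\ref{pr:completion}.

Since the incidence graph is a forest, every clique of $L$ with at least two vertices lies in one cluster. The elements of finite order of $G_b$ are the conjugates of the products of the generators of cliques. This gives (4).
\end{proof}

\begin{theorem}
\label{th:dimension}
Let $d_1,\ldots,d_m\ge 4$ be integers. There exist torsion-free, one-ended, residually finite hyperbolic groups $G_1,\ldots,G_m$ with isomorphic profinite completions such that
\[
\cd G_a=\mathop{\mathrm{asdim}}G_a=d_a,\qquad\dim\partial G_a=d_a-1
\]
for every $a$. If the numbers $d_a$ are distinct, then no two of the groups are quasi-isometric, and no two of their boundaries are homeomorphic.
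\end{theorem}

\begin{proof}
We may assume that $m\ge 2$. By Theorem~\ref{th:JS}, there are graphs $\Delta_a$ without induced cycles of length four such that $\vcd W_{\Delta_a}=d_a$. Each of them has an edge, as $d_a>1$.

Apply Theorem~\ref{th:main}, and take the kernels of the epimorphisms $\chi_a$. They have finite index, so they are one-ended, residually finite and hyperbolic. They are torsion-free and have cohomological dimensions $d_a$ by condition (3).

The completion of $\ker\chi_a$ is the kernel of the continuous extension of $\chi_a$. So these completions are isomorphic by condition (2). The remaining assertions follow from~\eqref{eq:dimensions}.
\end{proof}

\section{Examples}

In both examples $m=2$ and $F=\Q(\sqrt2)$. The hermitian forms are $\mathrm{diag}(1,1,-\sqrt2)$ and $\mathrm{diag}(1,1,\sqrt2)$, and the graph $\Delta_2$ is a single edge.

\subsection{Dimensions four and $d$}

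Let $W_{\Delta_1}$ be hyperbolic of virtual cohomological dimension $d>4$. Consider the lines whose types belong to $\Delta_1$.

In the graph of the first configuration, they span a tree-like union of copies of $\Delta_1$. So $W_{\Delta_1}$ is a subgroup of $G_1$. It is even a retract: send $s_\ell$ to the generator given by the type of $\ell$ if this type is in $\Delta_1$, and send the other involutions and the lattice to $1$.

In the graph of the second configuration, the lines of these types span a forest, although every line has neighbors of the same types as before. We have $\vcd G_2=4$, so $G_2$ has no subgroup isomorphic to $W_{\Delta_1}$. Nevertheless, $\wh G_2\cong\wh G_1$ retracts onto the profinite completion of $W_{\Delta_1}$.

The boundaries $\partial G_1$ and $\partial G_2$ have dimensions $d-1$ and $3$. Hence the dimension of a residually finite hyperbolic group cannot even be bounded in terms of the dimension of another one with the same finite quotients.

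\subsection{Torsion}
\label{ss:torsion}

Let $\Delta_1$ be a triangle, and let $\theta\in(\Z/2\Z)^I$ be its set of vertices. Consider the finite index subgroups
\[
G_a'=\chi_a^{-1}(\{0,\theta\}),\qquad a=1,2.
\]
They are residually finite and hyperbolic, and their completions are isomorphic by condition (2) of Theorem~\ref{th:main}.

The group $G_1'$ contains an element of order two, namely the product of the three commuting involutions of a cluster of the first kind. On the other hand, condition (4) shows that $\theta$ is not the image of an element of finite order of $G_2$. Since $\ker\chi_2$ is torsion-free, so is $G_2'$. Thus being torsion-free is not a profinite invariant of residually finite hyperbolic groups.

\end{document}
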